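\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\term}[1]{{\bf #1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathscr{L}^2}
\newcommand{\refl}{\mathsf{R}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Ra}{\mathrm{R}}
\newcommand{\ins}{\mathbin{\lrcorner}}

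\begin{document}

\title[The Ising model as a Segal CFT]{The critical Ising model converges to a conformal field theory in the sense of Segal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scaling limit of the critical square lattice Ising model is a conformal field theory in the sense of Segal, with bulk and boundary sectors and in every genus. On a surface tiled by squares, the partition function with prescribed data on boundary circles and intervals is an operator between transfer matrix state spaces. We show that these operators, once normalized, converge in trace norm as the tiling is refined. The limits depend only on the conformal structure. They belong to a projective unitary functor defined on all Riemann surfaces with parametrized circles, parametrized intervals and free boundary. The state spaces are those of the minimal model with $c=\frac12$, and the disc with three intervals gives the vertex operator of the free fermion. The main step is to write the lattice sewing identity along curved cuts, in coordinates built from s-holomorphic functions, where it has a conformally invariant limit.
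\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Scaling limit results about the critical Ising model}

Discrete complex analysis \cite{Smi,CS11,CS12} has led to proofs that the correlation functions of the critical Ising model have conformally covariant limits. This is known for the energy \cite{HS}, for the spin \cite{CI,CHI15}, for all primary fields in planar domains \cite{CHI21}, and on the torus \cite{BI}. The Virasoro algebra has been found on the lattice \cite{HKV} and in the limit of the quantum spin chain \cite{ZW,OS}.

A conformal field theory (CFT) is more than these pieces. In Segal's definition \cite{Seg} it assigns a Hilbert space to the circle, and a trace class operator, up to a scalar, to each Riemann surface with parametrized boundary. Sewing surfaces must correspond to composing operators. A boundary CFT has in addition a Hilbert space for the interval. Such functors have been built directly in the continuum for the chiral free fermion \cite{Ten} and for Liouville theory \cite{GKRV,GRW}. The axioms imitate the transfer matrices of statistical mechanics, so one expects the transfer operators of a critical model to converge to such a functor.

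Ameen, Kyt\"ol\"a, Park and Radnell \cite{AKPR} pointed out that no complete CFT had been obtained as a scaling limit even for the Ising model. They began a program towards the boundary CFT, guided by Segal's picture. Its second part \cite{AKP} proves that the individual matrix elements for one surface, the slit-strip, converge. The announced conclusion is that these limits encode the vertex operator algebra of the free fermion.

\subsection*{The main result}

Theorem~\ref{thm: main} obtains the whole functor from the lattice. It treats circles and intervals together, on surfaces of any topology, with any cone points and corners that a tiling by squares can have. The lattice operators converge in trace norm. Different tilings of the same Riemann surface give the same limit, and the sewing axiom holds along all analytic curves, whether or not they are straight in some tiling. For the disc with three intervals the theorem gives the vertex operator, and hence the conclusion announced in \cite{AKPR}.

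The difficulty comes from the sum over spin structures. For each spin structure, the fermionic Ward identities determine the amplitude up to a scalar. The Ising amplitude is the sum of these terms, so their relative weights matter. One must show that the weights converge, that they forget the lattice, and that they are compatible with every way of cutting the surface. Transfer matrices do not see this, because a curve which is straight in one tiling is curved in another.

We therefore give coordinates to the state space of an arbitrary lattice curve, using s-holomorphic functions in a thin cap attached along it. In these coordinates amplitudes are finite sums of exponentials of Green kernels, and sewing is a contour integral. Both have limits along curved cuts. Cutting a surface into discs then gives the weights. Every bordered Riemann surface carries lattices, so the sewing axiom is itself the limit of a lattice identity.

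\subsection*{Organization of this article}

\begin{description}
\item[Section~\ref{sec: continuum}] We define the surfaces, the state spaces and the lattice amplitudes, and state the theorem.
\item[Section~\ref{sec: discrete}] We decompose lattice amplitudes into spin structures and introduce the coordinates. This part is finite-dimensional algebra.
\item[Section~\ref{sec: limits}] We prove that the coordinates of amplitudes have conformally invariant limits.
\item[Section~\ref{sec: axioms}] We identify the limiting spaces, verify the axioms, and compute the vertex operator.
\end{description}

\subsection*{Novelty}

The expansion into spin structures is a version of the Kac--Ward formula on surfaces \cite{Cim,CCK}. We include a proof because we need it with boundary data. The diagonalization of the transfer matrices is classical. The regularity theory is that of Chelkak and Smirnov, and the real function spaces are those of \cite{AKPR}. Comparing partition functions by local surgery is a familiar idea, used for dimers in \cite{Dub}. The weights of the spin structures in genus two were studied, partly numerically, in \cite{CM}. The new ingredients are the coordinates on curved cuts, their convergence, and the derivation of the functor from them.

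The functor is projective, as in Segal's definition. We do not study the asymptotics of the scalar normalization, which contains the non-universal free energy. The physical boundary carries one conformal boundary condition, the free one, which is dual to the locally monochromatic condition of \cite{AKPR}.

\section{Continuum spaces and the main theorem}\label{sec: continuum}

In Sections~\ref{ssec: surfaces} and~\ref{ssec: states} we introduce the surfaces and the Hilbert spaces of the functor. Section~\ref{ssec: statement} defines the lattice amplitudes and states the result.

\subsection{Surfaces, sewing and spinors}\label{ssec: surfaces}

Let $I=[0,1]$ and $S=\bR/\bZ$. A \term{surface with cuts} is a compact Riemann surface $X$ with boundary, together with finitely many disjoint collars. A \term{collar} of type $\star\in\{I,S\}$ is an embedding of $\star\times[0,\eps_0]$ in $X$ which is conformal in the interior for the coordinate $x+\ii y$. It must map $\star\times\{0\}$ into $\partial X$, and for $\star=I$ also the two vertical sides. The image of $\star\times\{0\}$ is the \term{cut}, and only the germ of the collar along it matters. The rest of $\partial X$ is \term{free}.

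Two cuts of the same type are \term{sewn} by identifying $x$ with $1-x$. The \term{mirror image} $\overline X$ has the opposite complex structure, and its collars are composed with $x\mapsto1-x$.

A \term{spinor} is a holomorphic section $F\sqrt{\ud z}$ of a spin structure. It has a numerical value $F\sqrt\tau$ on a tangent vector $\tau$ once a \term{root} of $\tau$, i.e., a lift to the spin bundle, is chosen. We orient boundaries counterclockwise and continue roots along them. The values along a circular cut are then antiperiodic (type $\NS$, when the spin structure extends over a disc) or periodic (type $\Ra$). A spinor is \term{admissible} if on the free boundary it has the Riemann boundary values
\begin{equation}\label{eq: rbv}
F\sqrt\tau\in\ii\bR .
\end{equation}

\begin{lem}\label{lem: unique}
If $Y$ is connected, and $\partial Y$ is nonempty and entirely free, then every admissible spinor on $Y$ vanishes.
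\end{lem}
\begin{proof}
We have $0=\oint_{\partial Y}F^2\,\ud z=-\int_{\partial Y}|F|^2|\ud z|$.
\end{proof}

\subsection{State spaces}\label{ssec: states}

As in \cite{AKPR}, we view $\LL=L^2([0,1],\bC)$ as a real Hilbert space. Put
\[
\refl f=-\ii\overline f,\qquad [f,g]=\langle f,\refl g\rangle=-\im\int_0^1fg\,\ud x .
\]
There are three families of \term{modes}, each mode having an index $k$:
\begin{align*}
I:&\quad e_k=e^{-\ii\pi/4}e^{-\ii\pi kx}, && k=\tfrac12,\tfrac32,\dots;\\
\NS:&\quad e^{-2\pi\ii kx},\ \ii e^{-2\pi\ii kx}, && k=\tfrac12,\tfrac32,\dots;\\
\Ra:&\quad e^{-2\pi\ii kx},\ \ii e^{-2\pi\ii kx}, && k=1,2,\dots,\quad\text{and the constant $\ii$, with $k=0$.}
\end{align*}
Each family, together with its image under $\refl$, is an orthonormal basis of $\LL$. Let $\cF_I,\cF_\NS,\cF_\Ra$ be the real exterior Hilbert algebras generated by the modes. For a mode $e$, let $\Gamma(e)$ be exterior multiplication and $\Gamma(\refl e)$ its adjoint. The linear extension satisfies $\{\Gamma(f),\Gamma(g)\}=[f,g]$. The \term{state spaces} are
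\[
\cH_I=\cF_I,\qquad \cH_S=\cF_\NS^{\rm even}\oplus\cF_\Ra^{\rm odd}.
\]
The weight of a monomial is the sum of its indices, plus $\frac18$ in $\cF_\Ra$. The \term{energy} $E$ is $\pi$ times the weight on $\cH_I$, and $2\pi$ times the weight on $\cH_S$.

These are the usual fermionic realizations of the Ising CFT. Let $L(h)$ be the irreducible Virasoro module with $c=\frac12$ and highest weight $h$. The complexification of $\cH_I$ is $L(0)\oplus L(\frac12)$, with $E=\pi L_0$. That of $\cH_S$ is $\bigoplus_{h=0,1/2,1/16}L(h)\otimes L(h)$, with $E=2\pi(L_0+\overline L_0)$.

\subsection{Lattice amplitudes and their limits}\label{ssec: statement}

A surface with cuts is \term{tiled} if it is glued from unit squares along their sides, and each cut is the base of a flat rectangle or cylinder of tiles. The collar is then the flat coordinate divided by the length of the cut. Let $X_N$ be the result of dividing each tile into $N\times N$ tiles.

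We put a spin on each tile and set $\vartheta=\tanh\beta_c=\sqrt2-1$. A cut made of $\ell$ sides carries the Euclidean space $V_\ell$ of real functions of $n\in\{0,1\}^\ell$. The \term{lattice amplitude} $a(X)\in\bigotimes_jV_{\ell_j}$ is
\begin{equation}\label{eq: amplitude}
a(X)(n)=2^{-\#\text{tiles}}\sum_\sigma\prod_{\text{interior sides}}(1+\vartheta\sigma\sigma')\prod_{\text{cut sides }e}(\sqrt\vartheta\,\sigma_e)^{n_e}
=\sum_\gamma\vartheta^{|\gamma|}.
\end{equation}
Here $\sigma,\sigma',\sigma_e$ are the spins next to the side in question. The last sum runs over sets $\gamma$ of non-free sides which agree with $n$ on the cuts and contain an even number of sides of each tile. Cut sides count $\frac12$ in $|\gamma|$. Thus $a(X)$ is the Ising partition function with its boundary spins expanded in characters. On a disc, $\gamma$ is the set of domain walls in the dual description of \cite{AKPR,AKP}. When there are no cuts, we write $Z(X)$ for $a(X)$.

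Let $\Theta_\ell$ reverse the order of the sides. Sewing on the lattice is exactly contraction with the pairing $(u,v)=\langle u,\Theta_\ell v\rangle$. This pairing also turns amplitudes into operators, once some of the cuts are declared incoming. One row of tiles gives the transfer matrix. In Section~\ref{ssec: transfer} we define isometries $J_\ell\colon V_\ell\to\cH_\star$ that send its eigenvectors to the monomials with the same labels.

\begin{thm}\label{thm: main}
The operators $J_\ell\Theta_\ell J_\ell^*$ converge strongly to an orthogonal involution $\Theta$ of $\cH_\star$. To every surface with cuts $X$ one can assign a nonzero ray $\cA(X)=\bR_{>0}A\subset\bigotimes_j\cH_{\star_j}$ with the following properties.
\begin{itemize}
\item[(a)] \emph{Scaling limit.} If $X$ is tiled, then $\bigotimes_jJ_{\ell_j}\,a(X_N)/\|a(X_N)\|$ converges to the unit vector of $\cA(X)$ as $N\to\infty$. For any choice of incoming cuts, the corresponding operators converge in trace norm.
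\item[(b)] \emph{Conformal invariance and unitarity.} The ray $\cA(X)$ is invariant under conformal maps that preserve the collars. Disjoint unions go to tensor products, and $\cA(\overline X)=\bigotimes_j\Theta\,\cA(X)$.
\item[(c)] \emph{Sewing.} If $X^\#$ is obtained by sewing two cuts of $X$, then $\cA(X^\#)$ is the partial trace of $\cA(X)$ with respect to the pairing $\langle\cdot,\Theta\,\cdot\rangle$.
\item[(d)] \emph{Semigroup and Ward identities.} The strip and the cylinder $\star\times[0,t]$ give the operator $e^{-tE}$. In general $A$ is a finite sum, over spin structures $s$, of projections to $\bigotimes_j\cH_{\star_j}$ of vectors $A_s$ in the graded tensor product of the Fock spaces. They satisfy $\Gamma(F|_{\rm cuts})A_s=0$ for all admissible spinors $F$ of type $s$ that are holomorphic up to the cuts.
\item[(e)] \emph{Vertex operator.} Let $X$ be the upper half of the unit disc, with disjoint half-discs of radii $r_1$ and $r_0$ removed around $x_1>0$ and $0$. Take the three semicircles as cuts, with logarithmic collars, and the two small ones as incoming. Then $\cA(X)$ is proportional to
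\[
u\otimes v\mapsto \mathsf Y(r_1^{L_0}u,x_1)\,r_0^{L_0}v,
\]
where $\mathsf Y$ is the vertex operator of the free fermion vertex operator superalgebra $\cF_I$.
\end{itemize}
\end{thm}

Closed components are assigned the ray $\bR_{>0}$. Until Section~\ref{ssec: sewing} we assume that there are none.

\section{Discrete function spaces and decompositions}\label{sec: discrete}

In this section $X$ is any oriented surface glued from squares. Its cuts are arbitrary disjoint boundary paths, or boundary cycles with a base vertex. They need not be straight, and \eqref{eq: amplitude} still defines $a(X)$. Sections~\ref{ssec: clifford} and~\ref{ssec: spin} write $a(X)$ in terms of fermions, Section~\ref{ssec: transfer} recalls the transfer matrices, and Section~\ref{ssec: coordinates} introduces the coordinates.

\subsection{S-holomorphic spinors and Clifford generators}\label{ssec: clifford}

A discrete spinor $F$ has a value at the midpoint of each side. Let $w_1,\dots,w_4$ be the numbers $F\sqrt\tau$ on the consecutive sides of a tile, with $|\tau|=1$, and put $w_5=-w_1$. The spinor is \term{s-holomorphic} if in each tile
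\begin{equation}\label{eq: shol}
\im(e^{\ii\pi/8}w_j)=\im(e^{-\ii\pi/8}w_{j+1}),\qquad j=1,\dots,4 .
\end{equation}
This is the equality of projections in \cite[Section~3.2]{AKPR}. We call \eqref{eq: shol} the value at the corner between the two sides. The spinor is \term{admissible} if it also satisfies \eqref{eq: rbv} on the free sides.

Identify $V_\ell$ with $\Lambda(\bR^\ell)$, with creation operators $c_j^*$ and parity operator $\varpi$. For $w\in\bC^\ell$ set
\[
\Gamma(w)=\sum_j\big(\re(w_j)\,c_j-\im(w_j)\,c_j^*\big),\qquad w^\flat_j=\overline{w_{\ell+1-j}},\qquad (\varrho w)_j=\ii\,w_{\ell+1-j}.
\]
Define $\refl$ and $[\cdot,\cdot]$ as before, with a sum in place of the integral. Direct computation gives
\begin{equation}\label{eq: clifford}
\{\Gamma(w),\Gamma(w')\}=[w,w'],\qquad\Gamma(w)^*=\Gamma(\refl w),\qquad\Theta_\ell\Gamma(w)\Theta_\ell=\varpi\Gamma(w^\flat),
\end{equation}
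and therefore
\begin{equation}\label{eq: transpose}
(u,\Gamma(w)v)=(\varpi\Gamma(\varrho w)u,v).
\end{equation}
The values of one spinor as seen from the two sides of a cut differ by $\pm\varrho$. For several cuts we fix an order and identify $\bigotimes_jV_{\ell_j}$ with the exterior algebra of all cut sides.

\subsection{Decomposition into spin structures}\label{ssec: spin}

A single tile with four cut sides has the amplitude $\mathsf t=\exp(\vartheta\sum_{i<j}c_i^*c_j^*)|0\rangle$. Fix a spin structure $s$ on $X$, including a choice of root along each cut, and choose roots along the boundary of each tile. We agree that a generator $c^*$ changes sign together with its root. Then $\mathsf t$ depends neither on the roots nor on the starting side.

Take the graded tensor product of the vectors $\mathsf t$. An interior side appears in it twice, as $h$ and $h'$, and we label these so that $w_{h'}=-\ii w_h$. Contract them with $\langle0|(1+c_{h'}c_h)$, and contract each free side with $\langle0|$. The result is an even vector $a_s(X)$. It is given by the sum \eqref{eq: amplitude} with a sign $\epsilon_s(\gamma)$ in each term. When there are no cuts, we write $Z_s(X)$. Let $\Pi_s$ be the projection to even parity on the circles of type $\NS$ and odd parity on those of type $\Ra$.

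Regard the tiles as vertices of a graph drawn on $X$, and cut $X$ into discs along disjoint arcs transversal to this graph. The arcs may end on the free boundary or at base vertices. Let $p(\gamma)$ list the parities of $\gamma$ across the arcs and on the cuts.

\begin{prop}\label{prop: spin}
\begin{itemize}
\item[(i)] If $F$ is admissible of type $s$, then $\Gamma(F|_{\rm cuts})a_s(X)=0$. These boundary values form an isotropic subspace for $[\cdot,\cdot]$.
\item[(ii)] The sign $\epsilon_s(\gamma)$ depends only on $s$, on $p(\gamma)$ and on the topology of the arc system. On a disc, with the cuts in counterclockwise order and continuous roots, $a_s(X)=a(X)$.
\item[(iii)] We have $a(X)=\sum_sc_s\Pi_sa_s(X)$, with coefficients $c_s$ that depend only on the topology of the arc system.
\end{itemize}
\end{prop}
\begin{proof}
Write $w_j=\alpha_j-\ii\beta_j$. Then $\Gamma(w)\mathsf t=0$ if and only if $\beta_j=\vartheta(\sum_{i>j}\alpha_i-\sum_{i<j}\alpha_i)$ for all $j$. This is equivalent to the four relations $\beta_j-\vartheta\alpha_j=\beta_{j+1}+\vartheta\alpha_{j+1}$, which are \eqref{eq: shol} because $\vartheta=\tan\frac\pi8$. The covector of an interior side is annihilated by $\Gamma(w_h,w_{h'})$ when $w_{h'}=-\ii w_h$. That of a free side is annihilated when $\re w=0$. This proves the Ward identity. It also shows that $\sum_j\im w_j^2=0$ in each tile, and summing over the tiles gives isotropy.

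A disc can be assembled by inserting even blocks and contracting pairs of consecutive sides. Between two such sides the boundary turns clockwise by $\pi$, so with continuous roots $w_{h+1}=-\ii w_h$, and the contraction has no signs. Moving the first side to the last place produces a reordering sign and a change of root, which cancel on even vectors. Hence $a_s=a$ on a disc.

In general, $a_s(X)$ arises from the disc amplitudes by reordering the blocks and contracting the two copies of each arc. Thus $\epsilon_s(\gamma)=\kappa(p)\,s^p$. Here $\kappa(p)$ is the sign of the reordering, and $s$ is encoded by the relative signs of the roots, one for each arc and each cut. This proves (ii). Let $c_s$ be the Fourier coefficients of $\kappa$. Then
\begin{equation}\label{eq: one}
\textstyle\sum_sc_s\epsilon_s(\gamma)=1\qquad\text{for all }\gamma .
\end{equation}

It remains to insert $\Pi_s$. Let $\lambda$ be a simple cycle of the graph parallel to a circular cut. A thin annulus around $\lambda$ is a disc with the four blocks outer, seam, inner, seam. Contract this annulus first. Moving one seam past the inner block gives the sign $(\pm(-1)^{q})^{m}$. Here $q$ is the parity on the cut, $m$ is the occupation of the seam, and the upper sign is for type $\NS$. Replacing $\gamma$ by $\gamma+\lambda$ changes $m$ and nothing outside the annulus, so $\epsilon_s(\gamma+\lambda)=\pm(-1)^q\epsilon_s(\gamma)$. Averaging \eqref{eq: one} over $\gamma$ and $\gamma+\lambda$, for each circle, leaves exactly the terms selected by $\Pi_s$.
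\end{proof}

\subsection{Transfer matrices}\label{ssec: transfer}

Let $\mathsf A$ be the s-holomorphic continuation by one row, on the interval or on the circle of either type. The operator $T_s$ of one row satisfies $\Gamma(f)T_s=T_s\Gamma(\mathsf Af)$, by Proposition~\ref{prop: spin}(i) and \eqref{eq: transpose}. This determines it up to a scalar. On the circle, the transfer matrix $T$ equals $T_\NS$ on even vectors and $T_\Ra$ on odd vectors.

We recall the classical diagonalization \cite{Kau,FF}, in the form of \cite[Sections~3.3 and~4.1]{AKPR}. The operator $\mathsf A$ has an orthonormal eigenbasis consisting of $\ell$ discrete modes $\mathfrak f$ and their images $\refl\mathfrak f$. The mode of index $k$ has an eigenvalue $\Lambda_k\geq e^{ck/\ell}$. For fixed $k$, the rescaled mode $\sqrt\ell\,\mathfrak f(\ell x)$ converges uniformly to the continuum mode, and $\Lambda_k^\ell$ tends to $e^{\pi k}$ on the interval and to $e^{2\pi k}$ on the circle. (For the circle, apply \cite[Lemma~3.3]{AKPR} with the frequencies $2\pi k/\ell$.) The vectors $\Gamma(\mathfrak f_1)\cdots\Gamma(\mathfrak f_m)\Omega_s$, where $\Omega_s$ is the even vacuum vector, form an orthonormal eigenbasis of $T_s$ with eigenvalues $\lambda_s\prod\Lambda_{k_i}^{-1}$. Finally,
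\begin{equation}\label{eq: eighth}
(\lambda_\Ra/\lambda_\NS)^\ell\longrightarrow e^{-2\pi/8}.
\end{equation}

Sending these eigenvectors to the corresponding monomials defines $J_\ell$. The signs of the vacuum vectors will be fixed in Section~\ref{ssec: identification}. By the facts just listed,
\begin{equation}\label{eq: semigroup}
J_\ell\,(T/\|T\|)^{\lfloor t\ell\rfloor}J_\ell^*\longrightarrow e^{-tE}\qquad\text{in trace norm, for }t>0 .
\end{equation}

\subsection{Coordinates on curved cuts}\label{ssec: coordinates}

For each cut $j$ choose a \term{collar} $U_j\subset X$ and a \term{cap} $U_j'$, to be sewn on the outside. Both are discs or annuli of tiles whose remaining boundary is free. Let $\bA_j=U_j\cup U_j'$, and let $Y$ be $X$ with all caps attached. Put
\[
z_j=Z(\bA_j),\qquad z_j^s=Z_s(\bA_j),\qquad \cN(X)=Z(Y)\prod_jz_j^{-1/2}.
\]
We have $z_j^s=z_j$ except for type $\Ra$. In that case $z_j^s$ is the partition function with the couplings negated along a seam, so it is still positive. We assume the following property, which Lemma~\ref{lem: cousin} will establish for fine lattices.
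\begin{itemize}
\item[(U)] For every spin structure, $Y$ and the $\bA_j$ have no nonzero admissible spinors.
\end{itemize}

Admissibility is a square linear system. There are four real equations per tile, two unknowns per interior side, and one per free side. By (U), we can therefore prescribe any jump across the cuts and solve uniquely. Fix $s$, and let $W=\bigoplus_j\bC^{\ell_j}$. Let $L$, $L'$ and $L_X$ be the spaces of boundary values of admissible spinors on the collars, on the caps and on $X$. Then
\[
W=L\oplus L'=L_X\oplus L',
\]
and all three subspaces are isotropic. Let $P$ and $P_X$ be the projections along $L'$ onto $L$ and $L_X$. The difference $P-P_X$ has its range in $L'$ and is antisymmetric for $[\cdot,\cdot]$. It thus defines $Q_s\in\Lambda^2(L')$ by
\begin{equation}\label{eq: Q}
w\ins Q_s=(P-P_X)w ,
\end{equation}
where $\ins$ is the interior product for $[\cdot,\cdot]$.

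The vector $u_j=a_s(U_j)/\sqrt{z_j^s}$ is even, nonzero, and annihilated by $\Gamma(L)$. Since $V_{\ell_j}$ is an irreducible Clifford module, the map
\[
\Phi_j(l_1\wedge\dots\wedge l_k)=\Gamma(l_1)\cdots\Gamma(l_k)u_j
\]
is an isomorphism from $\Lambda(L_j')$ onto $V_{\ell_j}$. On a circle we use type $\NS$ in even degrees and type $\Ra$ in odd degrees. With $\Phi=\bigotimes_j\Phi_j$, the \term{coordinates} of the amplitude are
\[
\xi(X)=\Phi^{-1}a(X)/\cN(X)\ \in\ \Lambda(W).
\]
On $\Lambda(\bC^\ell)$ we define
\begin{equation}\label{eq: Theta}
\Theta(l_1\wedge\dots\wedge l_k)=(-1)^{k(k+1)/2}\,l_1^\flat\wedge\dots\wedge l_k^\flat .
\end{equation}

\begin{prop}\label{prop: coordinates}
\begin{itemize}
\item[(i)] The constant term of $\xi(X)$ is $1$, and
\begin{equation}\label{eq: xi}
\xi(X)=\sum_sc_s\,\frac{Z_s(Y)}{Z(Y)}\prod_j\Big(\frac{z_j}{z_j^s}\Big)^{1/2}\;\Pi_s\exp(Q_s).
\end{equation}
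\item[(ii)] Suppose that $X^\#$ is obtained by sewing the cuts $i$ and $j$, and that the cap of each is a copy of the collar of the other. Then $(\Phi_i\xi,\Phi_j\eta)=\langle\xi,\Theta\eta\rangle$ and $\cN(X^\#)\geq\cN(X)$.
\item[(iii)] We have $\xi(\overline X)=\bigotimes_j\Theta\,\xi(X)$. If $U_j'$ is the mirror image of $U_j$, then $\Phi_j$ is an isometry and $P$ is orthogonal on the cut $j$.
\end{itemize}
\end{prop}
\begin{proof}
(i) For $l\in L$, the operator $\Gamma(l)$ acts on $\Lambda(L')$ as $l\ins$. So $\exp(Q_s)$ is annihilated by $\Gamma(l-l\ins Q_s)=\Gamma(P_Xl)$, that is, by $\Gamma(L_X)$. A maximal isotropic subspace annihilates only one line. Hence $a_s(X)$ corresponds to a multiple of $\exp(Q_s)$. By \eqref{eq: transpose}, pairing with the caps $a_s(U_j')$ kills all terms of positive degree. This pairing takes the value $Z_s(Y)$ on $a_s(X)$ and $\prod_j\sqrt{z_j^s}$ on $\bigotimes_ju_j$, which gives the multiple. Now use Proposition~\ref{prop: spin}(iii). Pairing $a(X)$ with the caps $a(U_j')$ gives the constant term.

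(ii) The map $\varrho$ exchanges $L_j'$ with $L_i$. Move the generators of $\Phi_j\eta$ to the other side by \eqref{eq: transpose}. Monomials of different degrees then pair to zero. Monomials $\bigwedge l_a$ and $\bigwedge l_b'$ of degree $k$ pair to $(-1)^{k(k-1)/2}\det[l_a,\varrho l_b']$, since $(u_i,u_j)=1$. As $[l,\varrho l']=-\langle l,l'^\flat\rangle$, this is the stated formula.

For the inequality, let $\bA$ be the union of the two collars in the capped surface $Y^\#$, and let $M$ be its complement. They are joined by two sets of bonds, $K_1$ and $K_2$. The surface $Y$ consists of $M$ and two copies of $\bA$, one attached along each $K_i$. Expand these bonds into subsets $B_i\subset K_i$, and write $\sigma_{B}$ for the product of the spins at the ends of $B$ on the relevant side:
\begin{align*}
Z(Y^\#)&=Z(M)Z(\bA)\sum\vartheta^{|B_1|+|B_2|}\langle\sigma_{B_1}\sigma_{B_2}\rangle_M\,\langle\sigma_{B_1}\sigma_{B_2}\rangle_\bA,\\
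Z(Y)&=Z(M)Z(\bA)^2\sum\vartheta^{|B_1|+|B_2|}\langle\sigma_{B_1}\sigma_{B_2}\rangle_M\,\langle\sigma_{B_1}\rangle_\bA\langle\sigma_{B_2}\rangle_\bA .
\end{align*}
Griffiths' inequalities \cite{Gri}, $\langle\sigma_B\rangle\geq0$ and $\langle\sigma_B\sigma_{B'}\rangle\geq\langle\sigma_B\rangle\langle\sigma_{B'}\rangle$, give $Z(Y^\#)Z(\bA)\geq Z(Y)$.

(iii) The first claim follows from the last identity of \eqref{eq: clifford}. For a mirror cap we have $L'=\refl L$, which is orthogonal to $L$ by isotropy, and $\|u_j\|=1$. The first two identities of \eqref{eq: clifford} then show that $\Phi_j$ is an isometry.
\end{proof}

\section{Discrete complex analysis and scaling limit results}\label{sec: limits}

We now show that every ingredient of \eqref{eq: xi} has a conformally invariant limit. Section~\ref{ssec: grids} describes the lattices and Section~\ref{ssec: regularity} gives the a priori estimates. Section~\ref{ssec: kernels} treats the kernels $Q_s$, and Section~\ref{ssec: weights} the weights $Z_s/Z$.

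\subsection{Lattice approximations}\label{ssec: grids}

Let $Y$ be a compact Riemann surface with free boundary. A \term{grid} on $Y$ is a flat conformal metric with finitely many cone points, for which $\partial Y$ is piecewise smooth with positive angles, together with isometric charts away from the cone points and corners. The transition maps must be symmetries of $\bZ^2$, and the cone points must be lattice points. For $\delta=1/N$, a \term{lattice approximation} $Y_\delta$ is a surface with the topology of $Y$, made of the tiles of side $\delta$, whose boundary follows $\partial Y$ within $\OO(\delta)$.

A tiling is a grid. Moreover, \emph{every} bordered $Y$ has a grid without cone points or corners. Indeed $Y$ lies in an open Riemann surface, and every open Riemann surface has a holomorphic immersion in $\bC$ \cite{GN}. We pull back $\bZ^2$ by it.

For a surface with cuts $X$, choose small numbers $\eps_j>0$. The collars are $\{0\le y\le\eps_j\}$ and the caps are $\{-\eps_j\le y\le0\}$. They define $\bA_j$ and $Y$ as before. We use any grid on $Y$ which has no cone points or corners in the regions $\{-\eps_j<y\le\eps_j\}$. The cuts and the inner edges of the collars are replaced by staircase paths within distance $\OO(\delta)$.

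\subsection{Precompactness and the gluing estimate}\label{ssec: regularity}

We use the following facts from \cite[Proposition~3.6, Theorem~3.12, Lemma~3.14, Remark~6.3]{CS12} and \cite[Proposition~2.11]{CS11}; see also \cite[Sections~4.2--4.4]{AKPR}.
\begin{itemize}
\item[(H1)] An s-holomorphic $F$ locally has a primitive $H=\im\int F^2\,\ud z$ on vertices and tiles. It satisfies $H(v)-H(p)=\sqrt2\,\delta\,\chi^2$, where $\chi$ is the value at the corner $v$ of the tile $p$. If $F$ is admissible, $H$ is constant along the free boundary.
\item[(H2)] $H$ is subharmonic at flat interior vertices. It is superharmonic at tiles, with modified weights at the boundary. Both random walks satisfy the Beurling estimate: they cross an annulus of radii $r<R$ around a boundary point without hitting the boundary with probability at most $C(r/R)^\beta$.
\item[(H3)] If the oscillation of $H$ in a flat disc of radius $r$ is at most $M$, then $|F|\leq C\sqrt{M/r}$ and $|\nabla F|\leq C\sqrt{M/r^3}$ in the disc of half the radius.
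\item[(H4)] Suppose that admissible spinors converge locally uniformly, and that $H$ approaches its boundary value uniformly in $\delta$. Then the limit is holomorphic and satisfies \eqref{eq: rbv}.
\end{itemize}
At corners of large angle, the usual proof of the Beurling estimate applies with a smaller $\beta>0$. Our constants may depend on the surface and its grid.

The maximum principle also holds at a cone point $v$, as it does for general planar weights \cite{Che}. Let $\chi,\chi'$ be consecutive corner values at $v$, and let $v'$ be the neighbor between them. Then \eqref{eq: shol} gives
\[
H(v')-H(v)=\sqrt2\,\delta\,(\chi^2+\chi'^2-2\sqrt2\,\chi\chi').
\]
If all these differences are nonpositive, the corner values either all vanish or all have the same strict sign. The latter is impossible, since they change sign after one turn around $v$.

Fix $\kappa=\frac12-\frac\beta4$, and let $d(e)$ be $\delta$ plus the distance from the side $e$ to $\partial Y_\delta$. For a relatively open $O\subset Y$ put
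\[
\|F\|_O=\sup_{e\in O}d(e)^\kappa|F(e)| .
\]
Fixed small discs around the cone points are omitted from the supremum. The sets $O$ below either contain a neighborhood of such a disc or avoid it.

\begin{lem}\label{lem: compact}
Let $F_\delta$ be admissible in $O$, with $\|F_\delta\|_O$ bounded. Then a subsequence converges, locally uniformly away from the boundary and the cone points, to an admissible spinor on $O$. If the limit is zero, then along this subsequence $\|F_\delta\|_{O'}\to0$ for every $O'\Subset O$.
\end{lem}
\begin{proof}
Interior precompactness follows from (H3). Since $d^{-2\kappa}$ is integrable, $H$ minus its boundary value is bounded near each boundary point of $O$. By (H2) it is then $\OO(d^\beta)$, and by (H1) and (H3) we have $|F_\delta|\leq Cd^{(\beta-1)/2}$. So (H4) applies. Also $d^\kappa|F_\delta|\leq Cd^{\beta/4}$ is uniformly small near the boundary, which gives the last claim. Near a cone point $H$ is bounded by the maximum principle. Its harmonic limit extends across the point, and so do $F^2\,\ud z$ and $F\sqrt{\ud z}$.
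\end{proof}

\begin{lem}\label{lem: cousin}
Let $Y=O_1'\cup O_2'$ with $O_i'\Subset O_i$. For small $\delta$, all spinors $F_i$ admissible in $O_i$ satisfy
\[
\|F_1\|_{O_1'}+\|F_2\|_{O_2'}\leq C\,\|F_1-F_2\|_{O_1\cap O_2}.
\]
In particular {\rm(U)} holds. If $F_1-F_2$ is bounded in this norm and converges as $\delta\to0$, then $F_1$ and $F_2$ converge to the unique admissible spinors with the limiting difference.
\end{lem}
\begin{proof}
Otherwise there is a sequence for which the left side is $1$ and the norm on the right tends to $0$. Since the $O_i'$ cover $Y$, the norms $\|F_i\|_{O_i}$ are bounded. By Lemma~\ref{lem: compact}, subsequential limits of $F_1$ and $F_2$ join into a nonzero admissible spinor on $Y$. This contradicts Lemma~\ref{lem: unique}. The last claim follows from the same two lemmas.
\end{proof}

\subsection{Convergence of the kernels}\label{ssec: kernels}

Let $e'$ be a side of a cut, with direction $\tau$, and let $|f|=1$. Denote by $G_Y(\cdot\,;e',f)$ the admissible spinor on $Y_\delta$ which has two values at $e'$, differing by $f/\delta$. In the whole plane there is such a function $G_\bC$, which is $\OO(1/(|z-e'|+\delta))$ and converges to
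\begin{equation}\label{eq: pole}
\frac{f\tau}{2\pi\ii\,(z'-z)}
\end{equation}
when $e'\to z'$ \cite{Ken,HS}. Apply Lemma~\ref{lem: cousin} with $F_1=G_Y$ away from $z'$ and $F_2=G_Y-G_\bC$ near $z'$. We find that for interior $z'$ both converge. The limit of $G_Y$ is the unique admissible spinor with the principal part \eqref{eq: pole}. The same holds for $G_{\bA}$, where $\bA$ is any of the $\bA_j$. On an interval we also need a bound for poles near the endpoints.

\begin{lem}\label{lem: pole}
In the region $O=\{\eps_j/4<y<\eps_j/2\}$ of $\bA$ we have $\|G_\bA(\cdot\,;e',f)\|_O\leq C\,d(e')^{-\kappa}$, for all sides $e'$ of the cut.
\end{lem}
\begin{proof}
We may assume that $d=d(e')$ is small, so that $\bA$ is simply connected. The function $H$ of $G_\bA$ is constant on the boundary. It therefore has no period around $e'$, and we let it vanish on the boundary. Let $M$ be the maximum of $|H|$ outside the disc of radius $d/4$ around $e'$. We claim that
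\begin{equation}\label{eq: M}
M\leq C\big(\sqrt{M/d}+1/d\big).
\end{equation}

Suppose first that $d/\delta$ is large. By (H2), $M$ is attained on the circle of radius $d/4$. Also $|H|\leq(1-c)M$ on the circle of radius $d/2$, because from there the walks reach the boundary first with probability at least $c$. On this circle $|G_\bA|\leq C\sqrt{M/d}$ by (H3). The function $G^\dagger=G_\bA-G_\bC$ is s-holomorphic inside it, and hence is $\OO(\sqrt{M/d}+1/d)$ there. Let $H^\dagger$ be its primitive. Between the two circles, $H-H^\dagger=\im\int(2G_\bC G^\dagger+G_\bC^2)\,\ud z$ is constant up to an error $\OO(\sqrt{M/d}+1/d)$. The maximum principle for $H^\dagger$ in the disc now gives $M\leq(1-c)M+\OO(\sqrt{M/d}+1/d)$, which is \eqref{eq: M}.

If $d/\delta$ is bounded, take for $M$ the maximum over all of $\bA$. The inequalities (H2) fail only at the vertices and tiles of $e'$. By (H1) they fail there by $\OO(\sqrt{M/\delta}+1/\delta)$. The walks visit these points a bounded number of times on average, so \eqref{eq: M} holds again.

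Thus $M\leq C/d$. The Beurling estimate gives $|H|\leq Cd^{\beta-1}$ in a neighborhood of $O$. As in Lemma~\ref{lem: compact}, this implies $\|G_\bA\|_O\leq Cd^{(\beta-1)/2}$.
\end{proof}

We regard $w\in W$ as the spinor with $F\sqrt\tau=\delta^{-1/2}w_e$ on the side $e$, so that $[\cdot,\cdot]$ is a Riemann sum for $-\im\int FF'\,\ud z$. Elements of $\Lambda^k(W)$ then become kernels in $k$ points, with values in the real tensor product of the spinor fibers. Convergence of coordinates will mean convergence of these kernels at all interior points of the cuts.

\begin{prop}\label{prop: kernels}
We have $|Q_s(e,e')|\leq C\,d(e)^{-\kappa}d(e')^{-\kappa}$. The kernel $Q_s$ converges locally uniformly. Its limit depends only on $s$, on the $\eps_j$, and on the conformal class of $X$.
\end{prop}
\begin{proof}
Let $e'$ lie on the cut $j$. By \eqref{eq: Q}, the components of $Q_s(\cdot,e')$ are the restrictions of $G_{\bA_j}-G_Y$ to this cut, and of $-G_Y$ to the others. Apply Lemma~\ref{lem: cousin} with $F_1=G_Y$ outside $\{y\leq\eps_j/4\}$ and $F_2=G_Y-G_{\bA_j}$ in $\{y<\eps_j/2\}$. Lemma~\ref{lem: pole} bounds the difference. The limits are characterized by \eqref{eq: rbv} and \eqref{eq: pole}, and these conditions are conformally invariant.
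\end{proof}

In the collar coordinates the limit lies in $\Lambda^2(\bigoplus_j\LL)$, because $2\kappa<1$. Let $\bF=\Lambda(\LL)$, and define $\Theta$ on it by \eqref{eq: Theta} with $l^\flat(x)=\overline{l(1-x)}$.

\begin{lem}\label{lem: contraction}
Let $\xi_\delta$ and $\eta_\delta$ be finite linear combinations, with convergent coefficients, of parity components of exponentials of kernels as in Proposition~\ref{prop: kernels}. Contract them by $\langle\cdot,\Theta\,\cdot\rangle$ along any number of common cuts. The result converges to the same contraction of their limits.
\end{lem}
\begin{proof}
Fix the remaining variables at interior points. In each contracted variable, the pairing $\sum_j\re(w_jw'_{\ell+1-j})$ is a Riemann sum for $\pm\im\int FF'\,\ud z$ along the staircase. Its integrand is $\OO(d^{-2\kappa})$, and the cut meets the boundary transversally. So the term of each degree converges to the integral along the cut.

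By the canonical form of a two-vector, $\|Q^{\wedge m}/m!\|\leq\|Q\|^m/\sqrt{m!}$, and the norms $\|Q_s\|$ are bounded. Fixing the remaining variables only multiplies the exponentials by polynomials of bounded degree in vectors of bounded norm. By the Cauchy--Schwarz inequality, the sum over degrees converges uniformly in $\delta$.
\end{proof}

\subsection{Convergence of the weights of the spin structures}\label{ssec: weights}

\begin{prop}\label{prop: weights}
Let $Y$ be a bordered surface with free boundary. Then $Z_s(Y_\delta)/Z(Y_\delta)$ converges, and the limit is the same for all grids and lattice approximations. For an annulus the limit is positive.
\end{prop}
\begin{proof}
For a disc the ratio is $1$. Otherwise, given two grids, choose disjoint analytic arcs which cut $Y$ into a disc. We take them to be halves of symmetric analytic curves on the double of $Y$, so that they have collars, and to avoid the cone points and corners of both grids. Removing a thin strip around each arc splits $Y$ into a disc $D$ and a union of strips $D'$. Use caps that are copies of the opposite collars.

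Each of these pieces is a disc, so its coordinates are a single exponential $\exp(Q)$. Let $Z^{(p)}$ be the part of $Z(Y_\delta)$ with parities $p$ across the arcs. By Proposition~\ref{prop: coordinates}(ii),
\[
\frac{Z^{(p)}}{\cN(D)\,\cN(D')}=\big\langle\Pi^{(p)}\xi(D),\textstyle\bigotimes\Theta\,\xi(D')\big\rangle ,
\]
where $\Pi^{(p)}$ is the projection to these parities. By Proposition~\ref{prop: kernels} and Lemma~\ref{lem: contraction}, this converges to a number $\zeta_p$ which is the same for both grids. The inequality in Proposition~\ref{prop: coordinates}(ii) gives $\sum_p\zeta_p\geq1$. By Proposition~\ref{prop: spin}(ii),
\[
\frac{Z_s(Y_\delta)}{Z(Y_\delta)}\longrightarrow\frac{\sum_p\epsilon_s(p)\,\zeta_p}{\sum_p\zeta_p}.
\]

For an annulus we may now use the flat cylinder of $\ell\times m$ tiles, with $m/\ell$ convergent. Let $T$ be the transfer matrix of the interval of length $\ell$. The ratio for type $\Ra$ is
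\[
\frac{\operatorname{Tr}\varpi T^m}{\operatorname{Tr}T^m}=\prod_k\frac{1-\Lambda_k^{-m}}{1+\Lambda_k^{-m}} .
\]
It is bounded below because $\Lambda_k\geq e^{ck/\ell}$.
\end{proof}

Inserting Propositions~\ref{prop: kernels} and~\ref{prop: weights} into \eqref{eq: xi} gives the result of this section.

\begin{thm}\label{thm: coordinates}
Let $X$ be a surface with cuts and $\eps=(\eps_j)$ small cap sizes. For every grid on the capped surface and every lattice approximation, the coordinates $\xi(X_\delta)$ converge to a vector $\xi^\eps(X)\in\bigotimes_j\bF$ with constant term $1$. This vector depends only on $\eps$ and on the conformal class of $X$.
\end{thm}

Suppose that the cuts are straight. We then identify $\bC^\ell$ isometrically with step functions in $\LL$. The kernels $Q_s$ converge in $L^2$ by dominated convergence, so $\xi(X_\delta)\to\xi^\eps(X)$ \emph{in norm}. By Proposition~\ref{prop: coordinates}(iii), the map $\Psi_\ell^\eps=\Phi^{-1}\colon V_\ell\to\bF$ is in this case an isometry. It depends only on the type of the cut, on $\ell$, and on the number $\lfloor\eps\ell\rfloor$ of rows in the cap.

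\section{Segal's axioms and the vertex operator}\label{sec: axioms}

We now prove Theorem~\ref{thm: main}. Section~\ref{ssec: identification} moves the vectors $\xi^\eps(X)$ to the state spaces. Section~\ref{ssec: sewing} proves (a), (b) and (c), and Section~\ref{ssec: voa} proves (d) and (e).

\subsection{Identification of the state spaces}\label{ssec: identification}

Let $L_\eps,L_\eps'\subset\LL$ be the closures of the spaces of boundary values of admissible spinors that are holomorphic in a neighborhood of the collar and of the cap, respectively. They are orthogonal, by Cauchy's theorem and $L_\eps'=\refl L_\eps$. The discrete modes and their reflections extend to admissible spinors around the cut, and these extensions converge. Lemma~\ref{lem: cousin}, applied on $\bA$, shows that their components in $L\oplus L'$ converge in $\LL$ to components in $L_\eps\oplus L_\eps'$. In particular $\LL=L_\eps\oplus L_\eps'$.

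Let $\cH^\eps\subset\bF$ be $\Lambda(L_\eps')$. For the circle we take the even part for type $\NS$ and the odd part for type $\Ra$. The limit of $Q_s$ is holomorphic on the caps in each variable, so $\xi^\eps(X)\in\bigotimes_j\cH^{\eps_j}$. The space $\Lambda(L_\eps')$ is an irreducible Clifford module, with
\begin{equation}\label{eq: action}
\Gamma(w)=(1-P)w\wedge{}+Pw\ins{} .
\end{equation}

\begin{lem}\label{lem: identification}
The signs of the lattice vacuum vectors can be chosen so that, for every $\eps$, the isometries $\Psi_\ell^\eps$ map the eigenvectors with fixed labels to convergent sequences. The limits form an orthonormal basis of $\cH^\eps$.
\end{lem}
\begin{proof}
Apply Theorem~\ref{thm: coordinates} to $\lfloor t\ell\rfloor$ rows of tiles, with cap sizes $\eps$ and $\eps'$ and with $t>\eps+\eps'$. A multiple of $T^{\lfloor t\ell\rfloor}$, transported by $\Psi_\ell^\eps\otimes\Psi_\ell^{\eps'}$, then has a nonzero Hilbert--Schmidt limit. The largest eigenvalue is simple and uniformly separated from the others. Its eigenvector $v_\ell$ is fixed by $\Theta_\ell$, by the Perron--Frobenius theorem. Hence $\Psi_\ell^\eps v_\ell\otimes\Psi_\ell^{\eps'}v_\ell$ converges. On the circle the same is true for the top eigenvector of odd parity, since by \eqref{eq: eighth} its contribution does not vanish in the limit. If we choose the signs so that $\Psi_\ell^\eps v_\ell$ converges for one $\eps$, then it converges for all.

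The other eigenvectors arise from these by applying generators $\Gamma(\mathfrak f)$ and $\Gamma(\refl\mathfrak f)$. On the lattice these also act by \eqref{eq: action}, so they converge. The limit vectors are orthonormal, and they span $\cH^\eps$ by irreducibility.
\end{proof}

Use these bases to identify $\cH^\eps$ with $\cH_\star$. The identification respects the generators $\Gamma$. If $\Psi_\ell^\eps v_\ell$ converges in norm for some sequence $v_\ell\in V_\ell$, then $J_\ell v_\ell$ converges to the same vector, because its coefficients and its norm converge. Since $\Psi_\ell^\eps\Theta_\ell=\Theta\Psi_\ell^\eps$, the involution \eqref{eq: Theta} is the strong limit of $J_\ell\Theta_\ell J_\ell^*$. We define
\[
\cA(X)=\bR_{>0}\,\xi^\eps(X)\subset\bigotimes_j\cH_{\star_j}.
\]
By \eqref{eq: semigroup}, the strip and the cylinder give $e^{-tE}$ for all cap sizes. For general $X$, independence of $\eps$ is proved below.

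\subsection{Sewing and convergence}\label{ssec: sewing}

\begin{proof}[Proof of Theorem~\ref{thm: main}(a)--(c)]
\emph{Two surfaces.} Let $X^\#$ be obtained by sewing some cuts of $X$ to cuts of $X'$, and suppose that it has no closed components. Use equal cap sizes on the two sides of each sewn cut. Choose a grid without cone points or corners on the capped surface $Y^\#$. It induces grids on the capped versions of $X$ and $X'$, with the new caps being copies of the opposite collars. Lattice sewing and Proposition~\ref{prop: coordinates}(ii) give
\[
\frac{\cN(X_\delta^\#)}{\cN(X_\delta)\,\cN(X_\delta')}\;\xi(X_\delta^\#)=\text{the contraction of }\xi(X_\delta)\otimes\xi(X_\delta').
\]
The right side converges by Lemma~\ref{lem: contraction}. Comparing constant terms, the scalar on the left converges too, and its limit $\lambda$ is at least $1$. Therefore
\begin{equation}\label{eq: sewing}
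\lambda\,\xi^\eps(X^\#)=\text{the contraction of }\xi^\eps(X)\otimes\xi^\eps(X'),\qquad\lambda\geq1 .
\end{equation}
Theorem~\ref{thm: coordinates} is what allows this particular grid to be used for all three vectors.

\emph{Independence of the caps.} Sew a strip or cylinder of height $t$ to one cut of $X$, and keep the cap at its other end fixed. The left side of \eqref{eq: sewing} is then, up to $\lambda$, independent of the cap size at the sewn cut. The right side is a positive multiple of $e^{-tE}\xi^\eps(X)$. Since $e^{-tE}$ is injective, $\cA(X)$ does not depend on $\eps$.

\emph{Traces.} To sew two cuts of the same surface $X$, remove a strip or cylinder of height $t$ along one of them, and call the remainder $X^-$. By \eqref{eq: sewing}, $\cA(X)=e^{-tE}\cA(X^-)$. As $e^{-tE}$ is Hilbert--Schmidt, the partial trace of $\cA(X)$ exists. It is the contraction of $\cA(X^-)$ with the amplitude of the removed piece along both of its cuts. By \eqref{eq: sewing} this is $\cA(X^\#)$.

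\emph{Closed components.} If a closed component is created, we must check that its trace is positive. Remove a small disc $D$ from it, and contract the new circle last. It then suffices to pair $\xi^\eps(D)$ with $\xi^\eps(X)$, where the boundary of $X$ is one circular cut. We take $D$ to be the unit disc with its logarithmic collar. It is unchanged by sewing on cylinders. So $\xi^\eps(D)$ is an eigenvector of $E$, and it is the vacuum by the Ward identities below, whose proof does not use this step.

Let $D_t$ be the cylinder of height $t$ with one free end. By \eqref{eq: sewing}, $\xi^\eps(D_t)$ has a nonzero pairing with $\xi^\eps(D)$, and $\cA(D_{t+1})=e^{-tE}\cA(D_1)$. Both $\xi^\eps(D_t)$ and $\xi^\eps(D)$ have constant term $1$, so $\xi^\eps(D_t)\to\xi^\eps(D)$ as $t\to\infty$. The pairing of $\xi^\eps(X)$ with $\xi^\eps(D_t)$ is at least $1$ by \eqref{eq: sewing}, and so is its limit. This completes (c).

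Part (b) follows from Theorem~\ref{thm: coordinates} and Proposition~\ref{prop: coordinates}(iii).

\emph{Convergence.} If $X$ is tiled, its cuts are straight. So $\xi(X_N)\to\xi^\eps(X)$ in norm, and Section~\ref{ssec: identification} turns this into the norm convergence in (a). The same holds after $\lfloor t\ell_j\rfloor$ rows are removed along each cut, for small $t$. The operator of $X_N$ is thus a product of two operators that converge in Hilbert--Schmidt norm, one of which is a tensor product of the operators \eqref{eq: semigroup}. Hence it converges in trace norm.
\end{proof}

\begin{rmk}
Formula \eqref{eq: xi} also shows that $\cA(X)$ varies continuously when $X$ is deformed. The limits of $G_Y$ are the Szeg\H{o} kernels of the doubles, which depend continuously on the complex structure. The weights are locally uniformly convergent series in such kernels, by the proof of Proposition~\ref{prop: weights}, where a small deformation of $Y$ may be taken to be supported away from the arcs.
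\end{rmk}

\subsection{Ward identities and the vertex operator}\label{ssec: voa}

\begin{proof}[Proof of Theorem~\ref{thm: main}(d) and (e)]
The semigroup was identified above. Let $A_s$ be the multiple of $\exp(Q_s)$ that appears in the limit of \eqref{eq: xi}, and let $F$ be admissible on $X$. By \eqref{eq: pole} and the Sokhotski--Plemelj formula on the double, integrating the limit of $G_Y$ against $F|_{\rm cuts}$ solves the problem with this jump. By Lemma~\ref{lem: unique}, the solution is $F$ on $X$ and zero on the caps. The same integral of $G_\bA$ gives $PF$. Hence $PF\ins Q_s=F\ins Q_s=-(1-P)F$, and \eqref{eq: action} gives $\Gamma(F)\exp(Q_s)=0$. This proves (d).

For (e), put $\psi_{-k}=\Gamma(e_k)$ and $\psi_k=\Gamma(\refl e_k)$ for $k>0$. Then $\{\psi_k,\psi_l\}=\delta_{k+l,0}$, and $\psi(z)=\sum_k\psi_kz^{-k-1/2}$ is the field that generates the vertex operator superalgebra. The surface is a disc, so there is only one term $A_s$. Let $\mathsf U$ be its operator. By \eqref{eq: transpose}, the Ward identity reads
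\begin{equation}\label{eq: ward}
\Gamma(F|_{\rm out})\,\mathsf U=\mathsf U\big(\Gamma(F|_1)\otimes1+\varpi\otimes\Gamma(F|_0)\big).
\end{equation}
Here all three semicircles are oriented counterclockwise about their centers. Continuing the root along $\partial X$, and multiplying it by $-\ii$ on the incoming cuts, gives the same root $\sqrt\ii=e^{\ii\pi/4}$ at all three starting points.

Take $F=\ii f$, where $f$ is a real rational function with poles only at $0$, $x_1$ and $\infty$. In the coordinate $z=re^{\ii\pi x}$ we have
\[
\Gamma\big(\ii z^n\sqrt{\ud z}\big)=-\sqrt\pi\,r^{n+1/2}\psi_{n+1/2}=-\sqrt\pi\;r^{-L_0}\big(\operatorname{Res}_zz^n\psi(z)\big)r^{L_0}.
\]
Set $\mathsf U'=\mathsf U\circ(r_1^{-L_0}\otimes r_0^{-L_0})$ on vectors of finite energy. Then \eqref{eq: ward} becomes
\[
\operatorname{Res}_z\big(f_\infty(z)\psi(z)\big)\,\mathsf U'=\mathsf U'\Big(\operatorname{Res}_z\big(f_{x_1}(z)\psi(z)\big)\otimes1+\varpi\otimes\operatorname{Res}_z\big(f_0(z)\psi(z)\big)\Big).
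\]
Here $f_\infty$ and $f_0$ are the Laurent expansions of $f$ at $\infty$ and $0$, and $f_{x_1}$ is that of $f(x_1+z)$ at $z=0$. This is the Borcherds identity \cite{Kac} for $u\otimes v\mapsto\mathsf Y(u,x_1)v$. With $f$ a monomial in $z$, $z^{-1}$ or $(z-x_1)^{-1}$, it expresses any matrix element through matrix elements with fewer fermions. Its solutions therefore form a line, and (e) follows.
\end{proof}

\begin{rmk}
A truncated slit-strip is tiled. Map it conformally into the surface of part (e), with its three extremities directed towards $\infty$, $x_1$ and $0$. The complement consists of three discs with two cuts each, which implement the changes of local coordinates. By (a), (c) and (e), composing the limit of the slit-strip amplitudes with these three operators gives $\mathsf Y$. This is the recovery of the vertex operator algebra from the fusion coefficients that was proposed in \cite{AKPR}.
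\end{rmk}

\end{document}
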